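\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}

\title{Nonradial extinction profiles for the fast diffusion equation with an almost critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider rapidly decaying self-similar solutions of
\[
u_t=\Delta u^m\quad\text{in }\R^N,\qquad N\ge3,\quad 0<m<\tfrac{N-2}{N},
\]
which vanish in finite time. In the radial class there is a single profile up to scaling, with a single anomalous extinction rate. We prove that neither the profile nor the rate is universal. For $m$ slightly below $\frac{N-2}{N+2}$ there are nonradial, locally unique profiles with different rates. If $N\ge5$, infinitely many rates occur for each such $m$. The threshold is sharp: for $m\ge\frac{N-2}{N+2}$ every profile is radial.
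\end{abstract}

\section{Introduction and main results}

This paper is concerned with the way in which solutions of the fast diffusion equation
\begin{equation}\label{fde}
u_t=\Delta u^m\quad\text{in }\R^N\times(0,T),\qquad N\ge3,\quad 0<m<\frac{N-2}{N},
\end{equation}
vanish when the initial data decay rapidly, that is,
\begin{equation}\label{data}
0\le u(x,0)\le C\jp{x}^{-(N-2)/m},\qquad \jp{x}=(1+|x|^2)^{1/2}.
\end{equation}
Specifically, we look for solutions $u(x,t)=(T-t)^\alpha f\big((T-t)^\beta x\big)$, where the \emph{profile} $f\in C^2(\R^N)$ solves
\begin{equation}\label{prof}
\begin{cases}
\Delta f^m+\alpha f+\beta y\cdot\nabla f=0,\quad f>0,\qquad (1-m)\alpha=1+2\beta,\\
\lim_{|y|\to\infty}|y|^{N-2}f^m(y)\in(0,\infty).
\end{cases}
\end{equation}
No conservation law fixes $\beta$. It is part of the unknown, and is called an anomalous exponent.

\medskip

Equation (\ref{fde}) is a basic model of singular diffusion. At the Sobolev value $m_s=\frac{N-2}{N+2}$ it is the conformally flat Yamabe flow. Solutions satisfying (\ref{data}) become identically zero after a finite time $T$, see B\'enilan and Crandall \cite{BC}. The book of V\'azquez \cite{V} gives a general account.

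King \cite{K} derived formally that extinction should be described by a radial solution of (\ref{prof}). Peletier and Zhang \cite{PZ} proved that, for each $0<m<\frac{N-2}N$, problem (\ref{prof}) has a radial solution $f_*$ for exactly one pair $(\alpha_*,\beta_*)$, and that $f_*$ is unique up to scaling. Galaktionov and Peletier \cite{GP} then proved convergence to $f_*$, after rescaling, for rapidly decaying radial solutions. Del Pino and S\'aez \cite{PS} removed the radial assumption when $m=m_s$, using conformal invariance; see also Ye \cite{Y}. Nonradial convergence is also known for data with the slower tail of a Barenblatt solution \cite{BBDGV,DS}, but such data do not satisfy (\ref{data}). For $m\ne m_s$ the following question has, as far as we know, remained open (see \cite[Chapter 7]{V} for the background).

\begin{quote}
Do the profile $f_*$ and the rate $(T-t)^{\alpha_*}$ govern the extinction of all solutions of (\ref{fde})--(\ref{data}), radial or not? In particular, is $f_*$ the only profile?
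\end{quote}

We answer both parts in the negative, in every dimension.

\medskip

Our approach comes from the work of Ao, Wei and Yao \cite{AWY} on nodal radial solutions of $\Delta u-u+|u|^{p-1}u=0$. They treat the distance from $p$ to the Sobolev exponent as a singular perturbation parameter. A Liapunov--Schmidt reduction turns the equation into a balance between this parameter and the interaction of bubbles, and a derivative estimate for the reduced problem counts the solutions. Here the bubbles are positive and lie side by side, and the exponent is supercritical. That a small supercritical excess can balance the interaction of such bubbles was found by del Pino, Felmer and Musso \cite{PFM} in domains with a hole. Polygons of bubbles were used by Wei and Yan \cite{WY}, and estimates independent of the number of bubbles by Li, Wei and Xu \cite{LWX}, for the prescribed scalar curvature equation.

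\medskip

To state the results we normalize (\ref{prof}). The strong maximum principle at a maximum point of $f$ gives $\alpha>0$. Put $p=1/m$, $b=-\beta/\alpha$ and $w(y)=f^m(y/\sqrt\alpha)$. Then
\begin{equation}\label{P}
\Delta w+w^p-b\,y\cdot\nabla w^p=0,\qquad w>0,\qquad \lim_{|y|\to\infty}|y|^{N-2}w\in(0,\infty).
\end{equation}
Conversely, a solution $(w,b)$ with $1-m+2b>0$ gives a profile with
\begin{equation}\label{ab}
\alpha=\frac1{1-m+2b},\qquad \beta=-\frac b{1-m+2b}.
\end{equation}
The \emph{scaling} $w\mapsto\mu^\gamma w(\mu\,\cdot)$, where $\gamma=\frac2{p-1}$, preserves (\ref{P}) and $b$. We write
\[
q=\frac{N+2}{N-2},\quad p=q+\e,\quad U(z)=A\jp z^{2-N},\quad A=(N(N-2))^{\frac{N-2}4}.
\]
Thus $\Delta U+U^q=0$, and $\e>0$ means $m<m_s$.

Let $P$ be a finite subset of the unit sphere with at least two points, and let $G\subset O(N)$ be its symmetry group. We call $P$ \emph{admissible} if $G$ is transitive on $P$ and the stabilizer of a point $e\in P$ fixes only the multiples of $e$. Antipodal pairs are admissible, and so are the vertex sets of regular polygons and Platonic solids centered at the origin. Set
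\[
\sigma_P=\sum_{e'\in P\setminus\{e\}}|e-e'|^{2-N},\qquad
\kappa=\frac{2NA\int U^q}{(N-2)\int U^{q+1}}.
\]

We begin with the existence of nonradial profiles.

\begin{thm}\label{t1}
Let $N\ge3$ and let $P$ be admissible. There is $\e_0>0$ such that, if $1/m=q+\e$ and $0<\e<\e_0$, then (\ref{prof}) has a $G$-invariant solution $f_P$ which is not radial about any point. Its exponent satisfies $\beta_*<\beta_P<0$ and
\begin{equation}\label{beta}
\beta_P=-(1+o(1))\,\frac{(N+1)(N-2)}{4N}\,(\kappa\sigma_P)^{-\frac2{N-2}}\,\e^{\frac N{N-2}}\qquad\text{as }\e\to0.
\end{equation}
If $N\ge5$ and $P$ ranges over all regular polygons, then $\e_0$ and the term $o(1)$ are uniform in $P$.
\end{thm}

\begin{cor}\label{cor}
Let $N\ge3$ and let $m<m_s$ be sufficiently close to $m_s$. There is a smooth positive solution of (\ref{fde})--(\ref{data}), with extinction time $T$, such that
\[
(T-t)^{-\alpha_*}\|u(\cdot,t)\|_\infty\to0\qquad\text{as }t\to T.
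\]
It does not converge uniformly to $f_*$ under any choice of amplitudes, length scales and centers. The number of exponents $\alpha$ for which (\ref{prof}) is solvable tends to infinity as $m\uparrow m_s$. If $N\ge5$, there are infinitely many for each such $m$, and they accumulate at $\frac1{1-m}$.
\end{cor}

The profile $f_P$ is close to a sum of bubbles, and this property determines it. For $R>0$ write $RP=\{\xi_1,\dots,\xi_k\}$ and
\begin{equation}\label{W}
W=W_R=\sum_{j=1}^kU(\cdot-\xi_j),\qquad \ell(y)=\min_j\jp{y-\xi_j},\qquad d=\min_{i\ne j}|\xi_i-\xi_j|.
\end{equation}

\begin{thm}\label{t2}
In Theorem \ref{t1} one can choose $\e_0$ and a number $\delta_0>0$, with the same uniformity, so that the following holds for $0<\e<\e_0$. Up to scaling, (\ref{P}) has exactly one $G$-invariant solution $(w,b)$ such that
\[
|w-W_R|+\ell\,|\nabla(w-W_R)|\le\delta_0W_R\quad\text{in }\R^N
\]
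for some $R$ with $d\ge1/\delta_0$.
\end{thm}

The last theorem shows that $m_s$ is exactly the value at which uniqueness is lost.

\begin{thm}\label{t3}
Let $m_s\le m<\frac{N-2}N$. Every solution of (\ref{prof}) is radial, about the origin if $m>m_s$ and about some point if $m=m_s$. Hence $\beta=\beta_*$, and $f=f_*$ up to scaling and, when $m=m_s$, translation.
\end{thm}

\begin{rk}
We do not treat $m$ far below $m_s$, and we do not claim that the new profiles are stable. Theorem \ref{t3} classifies profiles; it does not prove convergence of general nonradial solutions for $m>m_s$.
\end{rk}

The reduction differs from that of \cite{AWY} in two ways. The two obstructions to solving the linearized equation are removed by the parameters $b$ and $\e$ themselves, so the reduced problem is a single equation $\e=\e(R)$. The derivative of $\e(R)$ is then estimated by letting the scale of the bubbles be complex.

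\medskip

Section 2 contains estimates for $b$ and for the approximate solutions. The reduction is carried out in Section 3. Theorems \ref{t1} and \ref{t2} and Corollary \ref{cor} are proved in Section 4, and Theorem \ref{t3} in Section 5. Potential estimates and some integrals are left to the appendices.

\medskip

Integrals are over $\R^N$ unless a domain is shown, $\Gamma$ is the fundamental solution of $-\Delta$, and $C$ is a positive constant which may change from line to line.

\section{The similarity exponent and the approximate solutions}

Let $(w,b)$ solve (\ref{P}). Since $p>\frac N{N-2}$, we have $|y|^2w^{p-1}\to0$ at infinity. Regard (\ref{P}) as a linear equation for $w$ on the balls $B_{|y|/2}(y)$. The Harnack inequality and interior gradient estimates give
\begin{equation}\label{grad}
|y||\nabla w|\le C w\quad\text{in }\R^N,
\end{equation}
with $C$ depending on the solution. We first record a Pohozaev identity.

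\begin{lem}\label{poh}
Let $Z=y\cdot\nabla w+\frac N{p+1}w$. Then
\begin{equation}\label{poh1}
\frac{(N-2)\e}{2(p+1)}\int|\nabla w|^2=bp\int w^{p-1}Z^2,\qquad
\int|\nabla w|^2=\Big(1+\frac{bpN}{p+1}\Big)\int w^{p+1}.
\end{equation}
In particular $b$ has the same sign as $\e$, and $b=0$ if $\e=0$.
\end{lem}

\begin{proof}
By (\ref{grad}) we may integrate by parts without boundary terms. This gives
\[
\int w^pZ=0,\qquad \int Z\Delta w=\Big(\frac{N-2}2-\frac N{p+1}\Big)\int|\nabla w|^2.
\]
Moreover $y\cdot\nabla w^p=pw^{p-1}Z-\frac{pN}{p+1}w^p$. Testing (\ref{P}) with $Z$ and with $w$ yields (\ref{poh1}). Finally $Z(0)>0$, so $Z\not\equiv0$.
\end{proof}

The next bound will separate the radial exponent from the new ones.

\begin{lem}\label{rad}
If $\e>0$ and $w=w(r)$ is radial, then $b\ge\frac{(N-2)\e}{2Np}$.
\end{lem}

\begin{proof}
We know that $b>0$. The function $g=r^{N-1}w'$ satisfies $g(0)=0$ and $g'-bprw^{p-1}g=-r^{N-1}w^p$. Hence $g<0$, and then $-g'\ge r^{N-1}w^p$. As $w$ decreases, $-w'\ge rw^p/N$. Integration gives $r^2w^{p-1}\le\frac{2N}{p-1}$.

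The Emden--Fowler transform $v(t)=r^\gamma w(r)$, $r=e^t$, solves
\[
v''+(N-2-2\gamma-bpv^{p-1})v'-\gamma(N-2-\gamma)v+(1+b\gamma p)v^p=0,
\]
and $v,v'\to0$ as $t\to\pm\infty$. Multiplying by $v'$, we find
\[
\int_\R(N-2-2\gamma-bpv^{p-1})(v')^2\,dt=0.
\]
Since $v^{p-1}\le\frac{2N}{p-1}$ and $N-2-2\gamma=\frac{(N-2)\e}{p-1}$, the result follows.
\end{proof}

From now until the end of Section 4 we treat two cases together.
\begin{itemize}
\item[(I)] $N\ge3$ and $P$ is a fixed admissible set. We put $\nu=N-2$. Constants may depend on $N$ and $P$.
\item[(II)] $N\ge5$ and $P$ is any regular polygon in the $(y_1,y_2)$-plane. We put $\nu=N-3$. Constants depend only on $N$, and $P$ may vary along sequences with $d\to\infty$.
\end{itemize}
In both cases
\begin{equation}\label{nu}
\nu(q-1)\ge 8/3.
\end{equation}
We assume that $\xi_1=Re_1$ and $d\ge2$, so that $R\ge d/2\ge1$. Put
\[
U_j=U(\cdot-\xi_j),\qquad S=\sum_{j\ge2}U_j,\qquad \eta=\sum_{j\ge2}|\xi_j-\xi_1|^{2-N}=\sigma_PR^{2-N}.
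\]

Let $\Omega$ be the set where $\xi_1$ is a nearest point of $RP$. On $\Omega$ we have $|y-\xi_j|\ge\max\{|y-\xi_1|,\frac12|\xi_j-\xi_1|\}$. In case (II) the $i$-th neighbors of $\xi_1$, for $i\le k/2$, are at distance at least $2id/\pi$ from $\xi_1$. Summing, we obtain in both cases
\begin{equation}\label{sum}
\sum_{j\ge2}|y-\xi_j|^{2-N}\le Cd^{2-N}\Big(1+\frac{|y-\xi_1|}d\Big)^{-\nu}\qquad\text{for }y\in\Omega.
\end{equation}
Therefore $d^{2-N}\le\eta\le Cd^{2-N}$, and $S\le C\eta$ on $\Omega$. In all of $\R^N$ we have
\begin{equation}\label{Wb}
W\le C\ell^{-\nu},\qquad \ell|\nabla W|\le(N-2)W,\qquad |y|/R\le2\ell.
\end{equation}
As $d\to\infty$,
\begin{equation}\label{loc}
W(\xi_1+\cdot)\to U\ \text{ in }C^1_{\rm loc},\qquad \eta^{-1}S(\xi_1+\cdot)\to A\ \text{ in }C^0_{\rm loc}.
\end{equation}

We use two weights, $h=1$ and $h=W$, and define
\[
\|\phi\|_h=\sup_{\R^N}\frac{|\phi|+\ell|\nabla\phi|}h,\qquad V=\ell^{-5/2}.
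\]
The norm $\|\cdot\|_W$ controls positivity and decay. The weaker norm $\|\cdot\|_1$ gives the sharp size of the errors. The following lemma is proved in Appendix A.

\begin{lem}\label{pot}
Let $L\ge1$ and $h\in\{1,W\}$.
\begin{enumerate}
\item[(a)] $\Gamma*V\le C$ and $\Gamma*(V1_{\{\ell>L\}})\le C(L^{-1/2}+d^{-1/2})$.
\item[(b)] If $|g|\le M_1Vh$ on $\{\ell\le L\}$ and $|g|\le M_2Vh$ on $\{\ell>L\}$, then
\[
\|\Gamma*g\|_h\le CM_1+CM_2(L^{-1/2}+d^{-1/2}).
\]
\item[(c)] If $d\to\infty$ along a sequence, $|g_n|\le CV$, and $g_n(\xi_1+\cdot)\to g$ locally uniformly, then $(\Gamma*g_n)(\xi_1+\cdot)\to\Gamma*g$ locally uniformly.
\end{enumerate}
\end{lem}

Next set
\[
Z_0=\tfrac{N-2}2U+z\cdot\nabla U,\qquad Z_1=\partial_1U,\qquad \chi_i=U^{q-1}Z_i,\qquad I=\int U^{q+1}.
\]
In Appendix B we check that, for $i,j\in\{0,1\}$,
\begin{gather}
q\,\Gamma*\chi_i=Z_i,\qquad \int U\chi_i=0,\qquad \int\chi_iZ_j=\frac{(N-2)^2I}{4(N+1)}\,\delta_{ij},\label{int1}\\
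\int Z_0U^q\log U=\frac{(N-2)^2I}{4N},\qquad q\int\chi_0=-\frac{N-2}2\int U^q.\label{int2}
\end{gather}
We also need the nondegeneracy of $U$ \cite{BE}: every solution of $\Delta\phi+qU^{q-1}\phi=0$ in $D^{1,2}(\R^N)$ is a linear combination of $Z_0,\partial_1U,\dots,\partial_NU$.

\begin{lem}\label{lim}
Let $\phi$ be bounded and continuous, let $|g|\le C\jp z^{-5/2}$, and suppose that $\phi=\Gamma*(qU^{q-1}\phi+g)$. Then $\int gZ_0=\int gZ_1=0$. If moreover $g=0$, $\int\phi\chi_0=\int\phi\chi_1=0$, and $\phi$ is invariant under the stabilizer of $e_1$ in $G$, then $\phi=0$.
\end{lem}

\begin{proof}
For the first assertion, multiply by $q\chi_i$ and use Fubini's theorem and (\ref{int1}). Suppose $g=0$. A bound $\phi=O(\jp z^{-s})$ with $s\ge0$ improves, by the equation, to $\phi=O(\jp z^{-\min\{s+1,N-2\}})$. Hence $\phi=O(\jp z^{2-N})$ and $\phi\in D^{1,2}$. Thus $\phi=c_0Z_0+c\cdot\nabla U$. By admissibility $c$ is a multiple of $e_1$, and (\ref{int1}) gives $\phi=0$.
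\end{proof}

We can now determine $b$ for any solution close to $W$.

\begin{lem}\label{basic}
Consider a sequence of $G$-invariant solutions $(w,b)$ of (\ref{P}) with $\e\to0$, $d\to\infty$ and $\|w-W\|_W\to0$. Then
\[
b=(1+o(1))\frac{(N+1)\e}{NqR^2}.
\]
\end{lem}

\begin{proof}
By (\ref{Wb}), $|Z|\le CRW$. Hence $w^{p+1}$ and $R^{-2}w^{p-1}Z^2$ are bounded by $CW^{p+1}\le CVW$. Since $U_j\le C\Gamma(\cdot-\xi_j)$, Lemma \ref{pot}(a) gives
\[
\frac1k\int_{\{\ell>L\}}VW\le C(L^{-1/2}+d^{-1/2}).
\]
Also $w(\xi_1+\cdot)\to U$ and $R^{-1}Z(\xi_1+\cdot)\to Z_1$ locally uniformly. By transitivity, all $k$ balls forming $\{\ell\le L\}$ contribute equally. Therefore
\[
\frac1k\int w^{p+1}\to I,\qquad \frac1{kR^2}\int w^{p-1}Z^2\to\frac{(N-2)^2I}{4(N+1)}.
\]
Now (\ref{poh1}) reads $bR^2=(1+o(1))\frac{N+1}{Nq}\,\e\,(1+\frac{bpN}{p+1})$, and we solve for $b$.
\end{proof}

\section{The Liapunov--Schmidt reduction}

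In this section $R$ is given, and the unknowns are $w$, $a=bR$ and $\e$. Let $\cX_h$ be the Banach space of triples $X=(\phi,a,\e)$, where $\phi$ is a complex-valued $G$-invariant $C^1$ function, $a,\e\in\mathbb C$, and
\[
\|X\|_h=\|\phi\|_h+|a|+|\e|<\infty.
\]
Since $W\le C$, we have $\cX_W\subset\cX_1$. For $0<\delta\le\frac1{12N}$, let $\cB_\delta$ be the closed ball of radius $\delta$ about $(W,0,0)$ in $\cX_W$. On $\cB_\delta$ we have $|w/W-1|\le\delta$, so the principal branch defines
\[
H(w,a,\e)=w^{q+\e}-\frac aR\,y\cdot\nabla w^{q+\e}.
\]
For complex $\mu$ near $1$ we define $U(\mu z)$ and $\chi_i(\mu z)$ by their explicit formulas, reading $|\mu z|^2$ as $\mu^2|z|^2$. We study the map
\[
\cF_\mu(w,a,\e)=\Big(w-\Gamma*H(w,a,\e),\ \int w\,\chi_0(\mu(\cdot-\xi_1)),\ \int w\,\chi_1(\mu(\cdot-\xi_1))\Big).
\]

For a real triple in $\cB_\delta$, the first component vanishes if and only if $(w,a/R)$ solves (\ref{P}) with $p=q+\e$. Indeed, for fixed $R$ we have $H=O(\jp y^{-p(N-2)})$ and $p(N-2)>N$, so $|y|^{N-2}\,\Gamma*H$ has a limit at infinity. If $w=\Gamma*H$, this limit is positive because $w\ge W/2$, and $w$ is smooth by elliptic regularity. The converse follows from Liouville's theorem.

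\subsection{The linear problem}

The derivative of $\cF_1$ at $(W,0,0)$ is
\[
\cL(\phi,a,\e)=\Big(\phi-\Gamma*g,\ \int\phi\,\chi_0(\cdot-\xi_1),\ \int\phi\,\chi_1(\cdot-\xi_1)\Big),
\]
where
\begin{equation}\label{g}
g=qW^{q-1}\phi-\frac aR\,y\cdot\nabla W^q+\e W^q\log W.
\end{equation}
By (\ref{nu}) and (\ref{Wb}), $|g|\le CVh\,\|(\phi,a,\e)\|_h$. Hence $\cL$ is bounded on $\cX_h$.

\begin{pop}\label{lin}
For $d$ large and $h\in\{1,W\}$, the operator $\cL$ is invertible on $\cX_h$, and $\|\cL^{-1}\|\le C$.
\end{pop}

\begin{proof}
We first show that $\|X\|_h\le C\|\cL X\|_h$ for large $d$. Otherwise there is a sequence with $d\to\infty$ and $X_n=(\phi_n,a_n,\e_n)$ such that $\|X_n\|_h=1$ and $\|\cL X_n\|_h\to0$. Along a subsequence, $a_n\to a$, $\e_n\to\e$, and $\phi_n(\xi_1+\cdot)$ converges locally uniformly to a bounded function $\phi$. This function is invariant under the stabilizer of $e_1$, which in case (II) does not depend on the polygon. By dominated convergence, $\int\phi\chi_i=0$. By (\ref{loc}) and Lemma \ref{pot}(c),
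\[
\phi=\Gamma*\big(qU^{q-1}\phi-aq\chi_1+\e U^q\log U\big).
\]
Lemma \ref{lim}, with (\ref{int1}), (\ref{int2}) and the oddness of $Z_1$, gives first $a=\e=0$ and then $\phi=0$.

Fix $L$. By transitivity, the functions $g_n$ given by (\ref{g}) tend to zero uniformly on $\{\ell\le L\}$, where $Vh$ is bounded below. Lemma \ref{pot}(b) now yields $\limsup\|\phi_n\|_h\le CL^{-1/2}$. For large $L$ this contradicts $\|X_n\|_h=1$.

It remains to show that $\cL$ is onto. Fix $P$ and $R$. The map $\phi\mapsto\Gamma*(W^{q-1}1_{B_M}\phi)$ is compact, by the Arzel\`a--Ascoli theorem and Lemma \ref{pot}(b). Since $W^{q-1}/V\to0$ at infinity, these maps converge in operator norm as $M\to\infty$. Thus $\cL$ is a compact perturbation of the identity. Being injective, it is invertible.
\end{proof}

\subsection{The nonlinear problem}

\begin{lem}\label{der}
The map $\cF_\mu(X)$ is holomorphic in $(X,\mu)$. For $X\in\cB_\delta$, $\mu$ near $1$ and $h\in\{1,W\}$,
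\[
\|(D\cF_\mu(X)-\cL)X'\|_h\le C(\delta+|\mu-1|)\|X'\|_h\qquad\text{for all }X'\in\cX_W.
\]
\end{lem}

\begin{proof}
Write $H=W\cH(y;s,t,a,\e)$, where $s=w/W$, $t=y\cdot\nabla w/(RW)$ and
\[
\cH=W^{p-1}(s^p-aps^{p-1}t),\qquad p=q+\e.
\]
The function $\cH$ is holomorphic on the polydisc $|s-1|<1$, $|t|<2N$, $|a|<1$, $|\e|<\frac1{6N}$. There it is bounded by $CV$, by (\ref{nu}) and (\ref{Wb}). For $X\in\cB_\delta$, the point $(s,t,a,\e)$ stays in a fixed smaller polydisc and is within $C\delta$ of its value at $(W,0,0)$. By Cauchy's estimates, the first and second derivatives of $\cH$ on the smaller polydisc are bounded by $CV$.

Together with Lemma \ref{pot}(b), this shows that $\Gamma*H$ is complex differentiable in the norm $\|\cdot\|_W$. For $X'=(\phi',a',\e')$,
\[
DH(X)X'=\cH_s\phi'+\cH_t\frac{y\cdot\nabla\phi'}R+W(\cH_aa'+\cH_\e\e').
\]
This differs from $DH(W,0,0)X'$ by at most $C\delta Vh\|X'\|_h$, and Lemma \ref{pot}(b) applies. For the last two components we use $|\chi_i(\mu z)-\chi_i(z)|\le C|\mu-1|\jp z^{-N-2}$.
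\end{proof}

As an approximate zero of $\cF_\mu$ we take $Y_\mu=(W_{R,\mu},0,0)$, where
\[
W_{R,\mu}=\sum_jU_{j,\mu},\qquad U_{j,\mu}=\mu^{\frac{N-2}2}U(\mu(\cdot-\xi_j)).
\]
It is holomorphic in $\mu$, and $\|W_{R,\mu}-W\|_W\le C|\mu-1|$.

\begin{lem}\label{err}
Uniformly for $\mu$ near $1$, we have $\|\cF_\mu(Y_\mu)\|_1\le C\eta$, and $\|\cF_\mu(Y_\mu)\|_W\to0$ as $d\to\infty$.
\end{lem}

\begin{proof}
The identities $U_{j,\mu}=\Gamma*U_{j,\mu}^q$ and $\int U_{1,\mu}\,\chi_i(\mu(\cdot-\xi_1))=0$ hold for real $\mu$, and hence for complex $\mu$ near $1$. The last two components of $\cF_\mu(Y_\mu)$ are therefore bounded by
\[
C\sum_{j\ge2}\int U_j\jp{y-\xi_1}^{-N-2}\,dy\le C\eta.
\]
The first component is $-\Gamma*E_\mu$, where $E_\mu=W_{R,\mu}^q-\sum_jU_{j,\mu}^q$. By the mean value inequality, $|E_\mu|\le CW^{q-1}S$ on $\Omega$. By symmetry,
\begin{equation}\label{E}
|E_\mu|\le CV\min\{\eta,W\}\quad\text{in }\R^N.
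\end{equation}
Lemma \ref{pot}(b) with $h=1$ gives the first claim. With $h=W$ it gives
\[
\|\Gamma*E_\mu\|_W\le CL^{N-2}\eta+C(L^{-1/2}+d^{-1/2})
\]
for every $L\ge1$, and this proves the second.
\end{proof}

\begin{pop}\label{non}
There are $\delta,\delta_1>0$ such that, for $d$ large and $|\mu-1|<\delta_1$, the map $\cF_\mu$ has exactly one zero $X_\mu$ in $\cB_\delta$. It is holomorphic in $\mu$ and real for real $\mu$. Moreover $Y_\mu\in\cB_{\delta/4}$ and, uniformly in $\mu$,
\begin{equation}\label{size}
\|X_\mu-Y_\mu\|_1\le C\eta,\qquad \|X_\mu-Y_\mu\|_W\to0\quad\text{as }d\to\infty.
\end{equation}
\end{pop}

\begin{proof}
Let $\mathcal T_\mu(X)=X-\cL^{-1}\cF_\mu(X)$. By Proposition \ref{lin} and Lemma \ref{der}, we can fix $\delta$ so that, for $|\mu-1|<\delta$, this map has Lipschitz constant at most $1/2$ on $\cB_\delta$ in both norms. In particular it has at most one fixed point there.

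Choose $\delta_1\le\delta$ so that $Y_\mu\in\cB_{\delta/4}$ for $|\mu-1|<\delta_1$. By Lemma \ref{err}, for large $d$ the closed ball of radius $\delta/2$ about $Y_\mu$ in $\cX_W$ is mapped into itself. The iterates of $Y_\mu$ converge, uniformly in $\mu$, to a fixed point $X_\mu$. They are holomorphic in $\mu$ and real for real $\mu$, and so is $X_\mu$. Finally $\|X_\mu-Y_\mu\|_h\le2\|\cL^{-1}\cF_\mu(Y_\mu)\|_h$ for both weights, which gives (\ref{size}).
\end{proof}

\subsection{Expansion of the reduced function}

We write $X_1=(w_R,a(R),\e(R))$. Then $(w_R,a(R)/R)$ is an exact solution of (\ref{P}) with $p=q+\e(R)$. For a prescribed $\e$ it remains to solve $\e(R)=\e$.

\begin{pop}\label{red}
For large $d$ the function $\e(R)$ is real analytic. As $d\to\infty$,
\[
\e(R)=(\kappa+o(1))\eta,\qquad R\,\e'(R)=-\big((N-2)\kappa+o(1)\big)\eta.
\]
\end{pop}

\begin{proof}
{\bf Step 1.} By (\ref{size}), $X_1\in\cB_{\delta'}$ with $\delta'\to0$. Lemma \ref{der} with $h=1$ gives
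\[
\|\cL(X_1-Y_1)+\cF_1(Y_1)\|_1\le C\delta'\|X_1-Y_1\|_1=o(\eta).
\]
Take any sequence with $d\to\infty$. By (\ref{size}), along a subsequence $a(R)/\eta\to\bar a$, $\e(R)/\eta\to\bar\e$, and $\eta^{-1}(w_R-W)(\xi_1+\cdot)$ converges locally uniformly to a bounded function $\phi$.

By (\ref{loc}) and the inequality $\sum_{j\ge2}U_j^q\le S^q$, we have $\eta^{-1}E_1(\xi_1+\cdot)\to qAU^{q-1}$ locally uniformly. In view of (\ref{E}) and Lemma \ref{pot}(c),
\[
\phi=\Gamma*\big(qU^{q-1}\phi-\bar aq\chi_1+\bar\e\,U^q\log U+qAU^{q-1}\big).
\]
Lemma \ref{lim}, together with (\ref{int1}) and (\ref{int2}), yields
\[
\bar\e\,\frac{(N-2)^2I}{4N}-A\,\frac{N-2}2\int U^q=0.
\]
Hence $\bar\e=\kappa$, which proves the first formula.

\medskip

{\bf Step 2.} Let $\e_\mu$ be the last component of $X_\mu$. We claim that, for large $d$,
\begin{equation}\label{scale}
\e_\mu=\e(\mu R)\qquad\text{for real }\mu\text{ with }|\mu-1|<\delta_1.
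\end{equation}
Let $\gamma=2/(q+\e(\mu R)-1)$ and consider the triple
\[
\big(\mu^\gamma w_{\mu R}(\mu\,\cdot),\ a(\mu R)/\mu,\ \e(\mu R)\big).
\]
We have $\mu^{(N-2)/2}W_{\mu R}(\mu\,\cdot)=W_{R,\mu}$ and $\gamma\to\frac{N-2}2$. So the distance in $\cX_W$ from this triple to $Y_\mu$ tends to zero, and the triple lies in $\cB_\delta$. By scaling it is a zero of $\cF_\mu$. It therefore equals $X_\mu$. This proves (\ref{scale}) and the analyticity of $\e(R)$.

\medskip

{\bf Step 3.} By (\ref{size}), the functions $\mu\mapsto\e_\mu/\eta$ are holomorphic and uniformly bounded on the disc $|\mu-1|<\delta_1$. By Step 1 and (\ref{scale}), they converge to $\kappa\mu^{2-N}$ for real $\mu$. Vitali's theorem shows that their derivatives at $\mu=1$ converge to $(2-N)\kappa$. This is the second formula.
\end{proof}

\section{The existence and uniqueness results}

Fix $d_0$ so large that, for $d\ge d_0$, Propositions \ref{non} and \ref{red} apply and
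\[
\tfrac12\kappa\eta\le\e(R)\le2\kappa\eta,\qquad \e'(R)<0.
\]
Recall that $\eta\ge d^{2-N}$. It follows that, for $0<\e<\frac12\kappa d_0^{2-N}$,
\begin{equation}\label{one}
\text{there is exactly one $R=R_\e$ with $d\ge d_0$ and $\e(R)=\e$.}
\end{equation}
At this radius $d^{2-N}\le2\e/\kappa$. Thus $d\to\infty$ as $\e\to0$, and
\begin{equation}\label{Re}
R_\e^{N-2}=(1+o(1))\kappa\sigma_P/\e.
\end{equation}
In case (II) all of this is uniform in $P$.

\medskip
\noindent{\bf Proof of Theorem \ref{t1}.}
Let $w=w_{R_\e}$ and $b=a(R_\e)/R_\e$. By Lemma \ref{basic},
\[
b=(1+o(1))\frac{(N+1)\e}{NqR_\e^2}.
\]
In particular $0<b<\frac{(N-2)\e}{2Np}$ for small $\e$. So $w$ defines a profile $f_P$. By (\ref{ab}), $\beta$ is a decreasing function of $b>0$, and Lemma \ref{rad} gives $\beta_*<\beta_P<0$. Since $q(1-m)\to\frac4{N-2}$, formula (\ref{beta}) follows from (\ref{ab}) and (\ref{Re}).

We have $W/2\le w\le2W$. By (\ref{Wb}), the set $\{w\ge A/2\}$ contains every $\xi_j$ and is contained in $\bigcup_jB_L(\xi_j)$, with $L$ independent of $\e$. For small $\e$ these balls are disjoint. Suppose $w$ were radial about $x_0$. The sphere about $x_0$ through $\xi_j$ is connected, so it would lie in $B_L(\xi_j)$. Then $x_0\in B_L(\xi_j)$ for every $j$, which is impossible.
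\qed

\medskip
\noindent{\bf Proof of Theorem \ref{t2}.}
For any $\delta_0>0$, the solution $w_{R_\e}$ has the required property when $\e$ is small. For uniqueness, take any sequence of $G$-invariant solutions $(w,b)$ with $\e\downarrow0$, $d\to\infty$ and $\|w-W\|_W\to0$. It suffices to show that eventually $w$ is a scaling of $w_{R_\e}$. By Lemma \ref{basic}, $bR\to0$.

For real $(\mu,s)$ near $(1,0)$, consider the map with components
\[
\int w(\xi_1+z)\,\chi_i(\mu(z-se_1))\,dz,\qquad i=0,1.
\]
By dominated convergence it tends uniformly to the map
\[
\Phi_i(\mu,s)=\mu^{-N}\int U(z/\mu+se_1)\chi_i(z)\,dz.
\]
At $(1,0)$ we have $\Phi=0$, $\partial_\mu\Phi_i=-\int Z_0\chi_i$ and $\partial_s\Phi_i=\int Z_1\chi_i$. This zero is nondegenerate by (\ref{int1}). By Brouwer degree, the approximating maps have zeros $(\mu,s)\to(1,0)$.

Put $\tilde w=\mu^{-\gamma}w(\cdot/\mu)$ and $R'=\mu(R+s)$. Then $(\tilde w,b)$ solves (\ref{P}), and $\int\tilde w\,\chi_i(\cdot-R'e_1)=0$ for $i=0,1$. Since
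\[
W_R(y/\mu)=\sum_{e\in P}U\big((y-R'e)/\mu+se\big),
\]
a termwise comparison shows that $\|\tilde w-W_{R'}\|_{W_{R'}}\to0$. Thus, at radius $R'$, the triple $(\tilde w,bR',\e)$ is eventually a zero of $\cF_1$ in $\cB_\delta$. Proposition \ref{non} gives $\tilde w=w_{R'}$, $bR'=a(R')$ and $\e=\e(R')$. By (\ref{one}), $R'=R_\e$.
\qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.}
Fix an admissible $P$ and let $u=(T-t)^{\alpha_P}f_P((T-t)^{\beta_P}x)$. It satisfies (\ref{data}), and
\[
\|u(\cdot,t)\|_\infty=\|f_P\|_\infty(T-t)^{\alpha_P},\qquad \alpha_P=\frac{1+2\beta_P}{1-m}>\alpha_*.
\]
Every rescaling of $u(\cdot,t)$ has the form $cf_P(\lambda\cdot+x)$. Suppose a sequence of these converges uniformly to $f_*$. Comparing maxima and then superlevel sets, we see that $c$, $1/c$, $\lambda$, $1/\lambda$ and $x$ stay bounded. In the limit $f_P$ is radial about a point, contrary to Theorem \ref{t1}.

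For the regular $k$-gon, $\sigma_P\ge(2\sin\frac\pi k)^{2-N}\to\infty$ as $k\to\infty$. By (\ref{beta}), any finite family of polygons with distinct $\sigma_P$ gives distinct exponents for small $\e$. If $N\ge5$, the uniformity of (\ref{beta}) shows that, for each fixed small $\e$, the negative numbers $\beta_P$ tend to $0$ as $k\to\infty$.
\qed

\section{The symmetry result}

\noindent{\bf Proof of Theorem \ref{t3}.}
If $m=m_s$, then $b=0$ by Lemma \ref{poh}. Every positive solution of $\Delta w+w^q=0$ in $\R^N$ is a translate of a scaling of $U$ \cite{CGS}, and the claim follows.

Let $m>m_s$, so that $b<0$. We use the method of moving planes \cite{GNN}; see \cite{NS} for its use on self-similar solutions of the semilinear heat equation. For $y_1\ge\lambda\ge0$ put
\[
w_\lambda(y)=w(2\lambda-y_1,y_2,\dots,y_N),\qquad D(y,\lambda)=w(y)-w_\lambda(y).
\]
Let $\cA_c[v]=\Delta v+v^p+|b|(y-ce_1)\cdot\nabla v^p$. Then $\cA_0[w]=\cA_{2\lambda}[w_\lambda]=0$, and so
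\begin{equation}\label{refl}
\cA_0[w_\lambda]=2\lambda|b|\,\partial_1w_\lambda^p,\qquad \cA_{2\lambda}[w]=-2\lambda|b|\,\partial_1w^p.
\end{equation}

{\bf Step 1.} Let $\theta=\frac{N-2}2$. We claim that there is $R_0$ with the following property. If $\lambda_0\ge0$ and $|y|^\theta D$ is positive somewhere in $\{(y,\lambda):y_1\ge\lambda\ge\lambda_0\}$, then its maximum over this set is attained at a point with $|y|\le R_0$.

The maximum is attained because $|y|^\theta D\le|y|^\theta w\to0$ at infinity. At a maximum point we have $y_1>\lambda$, so $\lambda$ can be increased. Hence $2\partial_1w_\lambda=\partial_\lambda D\le0$ there, and (\ref{refl}) gives $\cA_0[w]-\cA_0[w_\lambda]\ge0$. Maximality in $y$ gives
\[
y\cdot\nabla D=-\theta D,\qquad \Delta D\le-\theta^2D/|y|^2.
\]
Since $0<w_\lambda<w$ at this point, we have $w^p-w_\lambda^p\le pw^{p-1}D$ and $w^{p-1}-w_\lambda^{p-1}\le Cw^{p-2}D$. By (\ref{grad}),
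\[
y\cdot\nabla(w^p-w_\lambda^p)=pw_\lambda^{p-1}\,y\cdot\nabla D+p(w^{p-1}-w_\lambda^{p-1})\,y\cdot\nabla w\le Cw^{p-1}D.
\]
Altogether $\theta^2\le C|y|^2w^{p-1}(y)$. The right side tends to zero at infinity, and the claim follows.

\medskip

{\bf Step 2.} Let $\bar\lambda$ be the infimum of all $\lambda_0\ge0$ such that $D\le0$ whenever $y_1\ge\lambda\ge\lambda_0$. By Step 1, $\bar\lambda\le R_0$. On $\{y_1\ge\bar\lambda\}$ we have $D(\cdot,\bar\lambda)\le0$ and $\partial_1w\le0$.

Suppose $\bar\lambda>0$. By (\ref{refl}), the function $\cA_{2\bar\lambda}[w]-\cA_{2\bar\lambda}[w_{\bar\lambda}]$ is nonnegative on this half-space. It is not identically zero, because $w$ is positive and decays. It equals a linear elliptic operator with locally bounded coefficients applied to $D(\cdot,\bar\lambda)$. The strong maximum principle and Hopf's lemma give
\begin{equation}\label{hopf}
D(\cdot,\bar\lambda)<0\ \text{ for }y_1>\bar\lambda,\qquad \partial_1w<0\ \text{ for }y_1=\bar\lambda.
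\end{equation}
Now apply Step 1 with $\lambda_0\uparrow\bar\lambda$. We obtain $\lambda_n\to\bar\lambda$ and points $y^n\to\bar y$ with $y^n_1>\lambda_n$ and $D(y^n,\lambda_n)>0$. The first part of (\ref{hopf}) forces $\bar y_1=\bar\lambda$. The mean value theorem then gives $\partial_1w(\bar y)\ge0$, which contradicts the second part.

Thus $\bar\lambda=0$. The same holds in every direction, so $w$ is radial about the origin. The last assertion of the theorem follows from the radial uniqueness theorem of \cite{PZ} quoted in the introduction.
\qed

\section{Appendices}

\subsection{Appendix A}

Here we prove Lemma \ref{pot}. We use the fact that the Newtonian potential of a nonnegative radial function $F$ in $\R^n$, $n\ge3$, is largest at the origin, where it equals $\frac1{n-2}\int_0^\infty rF(r)\,dr$.

\medskip

(a) We prove the second estimate for all $L\ge1/2$; the case $L=1/2$ gives the first. Let $\rho(y)=\min_j|y-\xi_j|$ and $F_L(z)=\max\{L,|z|\}^{-5/2}1_{\{|z|\le d/4\}}$. Then
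\[
V1_{\{\ell>L\}}\le\sum_jF_L(\cdot-\xi_j)+C(d+\rho)^{-5/2}.
\]
By symmetry it suffices to estimate the potential at $x\in\Omega$. The term $j=1$ contributes at most $CL^{-1/2}$. For $j\ge2$ we have $|x-\xi_j|\ge d/2$. By (\ref{sum}), these terms together contribute at most
\[
Cd^{N-5/2}\sum_{j\ge2}|x-\xi_j|^{2-N}\le Cd^{-1/2}.
\]

It remains to treat $(d+\rho)^{-5/2}$. In case (I) it is at most $\sum_j(d+|y-\xi_j|)^{-5/2}$, whose potential is at most $Cd^{-1/2}$. In case (II) it is at most $(d+|y''|)^{-5/2}$, where $y''=(y_3,\dots,y_N)$. Integrating $\Gamma$ in the first two variables gives the fundamental solution in $\R^{N-2}$, and $N-2\ge3$. So the potential is again at most $Cd^{-1/2}$.

\medskip

(b) One of $|x-z|$ and $|z-y|$ is at least $|x-y|/2$. This gives the classical $3G$ inequality
\[
\Gamma(x-z)\Gamma(z-y)\le2^{N-2}\,\Gamma(x-y)\big(\Gamma(x-z)+\Gamma(z-y)\big).
\]
Since $W=\Gamma*\sum_jU_j^q$, it follows that for every $F\ge0$
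\[
\Gamma*(FW)\le2^{N-1}\|\Gamma*F\|_\infty W.
\]
Together with (a), this bounds $|\Gamma*g|/h$ as required, for both weights.

On the ball $B$ of radius $\ell(y)/2$ about $y$, the functions $\ell$ and $W$ are comparable to their values at $y$. Hence
\[
\ell(y)|\nabla\Gamma*g(y)|\le C\sup_B\big(|\Gamma*g|+\ell^2|g|\big).
\]
Since $\ell^2|g|\le(M_1+M_2L^{-1/2})h$, the gradient bound follows.

\medskip

(c) Fix $L$ and evaluate the potential at $\xi_1+z$, with $z$ in a compact set. By (a), the region $\{\ell>L\}$ contributes $O(L^{-1/2}+d^{-1/2})$. The balls $\{\jp{y-\xi_j}\le L\}$ with $j\ge2$ contribute $O(L^N\eta)$. The contribution of the remaining ball converges uniformly to $\Gamma*(g1_{\{\jp\cdot\le L\}})(z)$. Since $|g|\le C\jp\cdot^{-5/2}$, we conclude by letting $L\to\infty$.
\qed

\subsection{Appendix B}

Here we verify (\ref{int1}) and (\ref{int2}). Let $U^{(\mu)}=\mu^{(N-2)/2}U(\mu\,\cdot)$, so that $Z_0=\partial_\mu U^{(\mu)}$ at $\mu=1$. The relation $U=\Gamma*U^q$ and the integral $\int U^{q+1}$ are invariant under these dilations and under translations. Differentiating gives the first two identities in (\ref{int1}).

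Under stereographic projection, $U^{q+1}dz$ is a multiple of the uniform measure on $S^N$, and
\[
Z_0=\frac{N-2}2\,\frac{1-|z|^2}{1+|z|^2}\,U,\qquad Z_1=-\frac{N-2}2\,\frac{2z_1}{1+|z|^2}\,U.
\]
The two factors depending on $z$ in front of $U$ are distinct coordinate functions on $S^N$. They are orthogonal and have mean square $\frac1{N+1}$. This proves the third identity in (\ref{int1}).

Finally,
\begin{gather*}
\int(U^{(\mu)})^{q+1}\log U^{(\mu)}=\int U^{q+1}\log U+\frac{N-2}2\,I\log\mu,\\
\int(U^{(\mu)})^q=\mu^{-\frac{N-2}2}\int U^q.
\end{gather*}
Differentiating at $\mu=1$ and using $\int U^qZ_0=0$, we obtain (\ref{int2}).

\end{document}
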